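\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\title{A cube-root bound for Chowla's cosine problem,\\ and a counterexample to Chowla's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that every set $A$ of $n\geq 2$ positive integers satisfies
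$$\min_{x\in[0,2\pi]}\sum_{a\in A}\cos(ax)\leq-\Omega\Big(\frac{n^{1/3}}{\log n}\Big).$$
This improves the exponent $1/10$ of Jin, Milojevi\'c, Tomon and Zhang, and the best previous exponent $1/4$, due to Shankar. We also disprove Chowla's conjecture (1965) that the minimum is always at most $-\Omega(\sqrt n)$. For every large $n$, we construct an $n$-element set whose cosine polynomial is everywhere at least $-\sqrt n/(\log\log n)^{c}$, where $c>0$ is an absolute constant.
\end{abstract}

\section{Introduction}

A recurring question in harmonic analysis is how strongly the Fourier transform of a function is constrained when the function takes only the values $0$ and $1$. Chowla's cosine problem asks how close such a transform can come to being nonnegative. For a finite set $A$ of positive integers, write
$$K(A)=-\min_{x\in[0,2\pi]}\sum_{a\in A}\cos(ax),\qquad\text{and let}\qquad K(n)=\inf_{|A|=n}K(A).$$
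The cosine polynomial has mean zero and standard deviation of order $\sqrt n$, and Chowla \cite{C65} conjectured that $K(n)=\Omega(\sqrt n)$.

This paper improves the known bounds on $K(n)$ in both directions. We show that there is an absolute constant $c>0$ such that, for large $n$,
$$\Omega\Big(\frac{n^{1/3}}{\log n}\Big)\leq K(n)\leq\frac{\sqrt n}{(\log\log n)^c}.$$
In particular, the conjecture is false. The order of magnitude of $K(n)$ remains open.

\subsection{Lower bounds}

Ankeny and Chowla \cite{C52} asked whether $K(n)$ tends to infinity, and Uchiyama and Uchiyama \cite{UU60} showed that it does. The solution of Littlewood's $L_1$-problem \cite{K81,MPS81} gives $K(n)=\Omega(\log n)$. Bourgain \cite{B86} obtained the first superlogarithmic bound, which Ruzsa \cite{R04} sharpened to $\exp(\Omega(\sqrt{\log n}))$.

Polynomial bounds appeared in 2025. Jin, Milojevi\'c, Tomon and Zhang \cite{JMTZ} proved $K(n)\geq n^{1/10-o(1)}$ by finding large cliques in graphs without very negative eigenvalues, and Yip \cite{Yip} refined their method to reach the exponent $1/6.43$. Independently, Bedert \cite{Bed} found a Fourier-analytic proof, whose latest version gives $n^{1/5-o(1)}$. Shankar removed the $o(1)$ term \cite{Sh1}, and then proved the best previous bound \cite{Sh2}, namely $K(n)=\Omega((n/\log n)^{1/4})$. For dense sets $A\subseteq[1,Cn]$, Bu et al.\ \cite{Bu} obtained the exponent $1/4$ with no logarithmic loss. Our first result raises both exponents to $1/3$.

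\begin{theorem}\label{thm:lower}
Every set $A$ of $n\geq2$ positive integers satisfies $K(A)=\Omega(n^{1/3}/\log n)$. If moreover $A\subseteq[1,Cn]$, then $K(A)=\Omega(C^{-2/3}n^{1/3})$.
\end{theorem}

The proof is short, and it is given in Section~\ref{sec:lower}.

\subsection{Chowla's conjecture}

The positive differences of a Sidon set show that $K(n)=O(\sqrt n)$. Until now, only the constant in this bound had been improved, the record being $K(n)\leq(1/2+o(1))\sqrt n$ by Bu et al.\ \cite{Bu}. Our second result shows that the constant can be made arbitrarily small.

\begin{theorem}\label{thm:upper}
There is an absolute constant $c>0$ such that for every sufficiently large $n$, some set $A$ of $n$ positive integers satisfies
$$\sum_{a\in A}\cos(ax)\geq-\frac{\sqrt n}{(\log\log n)^c}\qquad\text{for every }x\in\bR.$$
\end{theorem}

The main ingredient is a statement about cyclic groups. It says that the values of a vector-valued function can be confined to an almost arbitrary convex set, with no real loss of variance, while each coordinate has an almost nonnegative Fourier transform. For a function $g$ on $\bZ/N\bZ$, we write $\widehat g(\xi)=\sum_z g(z)e^{-2\pi i z\xi/N}$.

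\begin{theorem}\label{thm:cyclic}
There is an absolute constant $C$ such that the following holds for every sufficiently large $B$. Let $R\leq B$, and let $Z$ be a random vector in $\bR^R$ with mean zero, identity covariance matrix and $|Z|\leq B$. Let $\cC$ be a closed convex set containing all values of $Z$. Let $N=pq$, where $p,q$ are primes with $\exp\exp(B^C)\leq p<q\leq(1+1/B)p$. Then there is an even function $g=(g_1,\dots,g_R):\bZ/N\bZ\to\bR^R$ with $g(0)=0$ such that
\begin{itemize}
\item[(i)] every value of $g$ is within distance $O(1/B)$ of $\cC$,
\item[(ii)] $\frac1N\sum_z g_m(z)^2\geq1-O(1/B)$ for every $m$,
\item[(iii)] $-O(\sqrt N/B)\leq\widehat{g_m}(\xi)\leq O(B\sqrt N)$ for every $m$ and $\xi$.
\end{itemize}
\end{theorem}

We deduce Theorem~\ref{thm:upper} from this in Section~\ref{sec:upper}, and prove Theorem~\ref{thm:cyclic} in Sections~\ref{sec:phase1} and~\ref{sec:phase2}. A related problem, with two-sided bounds and coefficients $\pm1$, is the construction of flat Littlewood polynomials \cite{BBMST,OAI}. We do not use those results.

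\section{Proof overview and organization}

We begin with Theorem~\ref{thm:lower}. Let $W$ be twice the cosine polynomial, shifted by a constant $\kappa\approx2K(A)$ to make it positive. Since the nonconstant Fourier coefficients of $W$ are $0$ or $1$, we have $W*W=W+\kappa^2-\kappa$. Give a triple with $x_1+x_2+x_3=0$ the weight $W(x_1)W(x_2)W(x_3)$. This is the measure behind Shankar's reversible kernel \cite{Sh2}. If $H$ is an odd function with frequencies in $A\cup-A$, then $W*H=H$, and this forces the ratio $H/W$ to take nearly opposite values at any two points of a typical triple. Three numbers can be pairwise opposite only if they vanish, so $W$ and $H$ are rarely large at the same place. On the other hand, if $H$ is the conjugate function of $W$, then complex analysis shows that they must often be large together.

The ratio $H/W$ plays the role of the score function in the proof of the Stam--Blachman inequality \cite{Bla}. Playing an odd function against an even one is also central to Bedert's argument \cite{Bed}.

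\medskip\noindent
Next, consider Theorem~\ref{thm:upper}. In finite groups the square-root bound fails easily: a union of $\eps p$ lines through the origin of $\bF_p^2$ has about $\eps p^2$ points, and its Fourier transform is at least $-\eps p$. To move such an example to $\bZ$, one multiplies it by a positive definite cutoff, and then it is no longer Boolean. We get around this by using many cutoffs at once. We take
$$f(z)=\rho(z/N)+\sum_m\phi_m(z/N)g_m(z),$$
where $\rho$ and the $\phi_m$ are positive definite. The cutoffs are designed, together with a random vector $Z$, so that $\rho+\sum_mZ_m\phi_m$ is nearly Boolean. Theorem~\ref{thm:cyclic} supplies periodic functions $g_m$ that imitate $Z$ and are almost positive definite. Then $f$ is nearly Boolean and almost positive definite, and we round it using Spencer's theorem, as was done for other trigonometric polynomials in \cite{Kol,BBMST}.

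The function in Theorem~\ref{thm:cyclic} is built on $\bF_p\times\bF_q$, in two phases.

\begin{description}
\item[Phase 1.] We find two families of trigonometric polynomials which have the same Fourier coefficients, shared out differently. Those in the first family take values near $\cC$, and those in the second are almost nonnegative. This rests on the central limit theorem: a single Fourier coefficient of a random function depends on little more than the covariance of its values.

\item[Phase 2.] We arrange the coefficients in a sparse matrix, so that each row holds a polynomial of the first family and each column one of the second. As in the Maiorana--McFarland construction \cite{McF}, the rows then describe a function and the columns its Fourier transform. Rows and columns are labelled by a long box of monomials, which is almost invariant under multiplication by each variable. The same device is used in interference alignment \cite{CJ}.
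\end{description}

\section{Preliminaries}

We write $\bT=\bR/\bZ$, $e(x)=e^{2\pi ix}$ and $[n]=\{1,\dots,n\}$. Tori carry the uniform probability measure, $|\cdot|$ is the Euclidean norm, and all implied constants are absolute. From now on, cosine polynomials are written as $\sum_{a\in A}\cos(2\pi ax)$ with $x\in\bT$. For a finitely supported $f:\bZ\to\bR$, let $\widehat f(x)=\sum_zf(z)e(-zx)$. For a function $\Phi$ on $\{-1,1\}^r$ and $S\subseteq[r]$, let $\widehat\Phi(S)=2^{-r}\sum_u\Phi(u)\prod_{i\in S}u_i$.

An even real function $\phi$ on $\bR$ or $\bZ$ is \emph{positive definite} if every matrix $(\phi(x_i-x_j))_{i,j}$ is positive semidefinite. In this case $|\phi|\leq\phi(0)$. The class is closed under sums, positive multiples, pointwise limits, dilations, restriction from $\bR$ to $\bZ$, and products, the last by the Schur product theorem. It contains $\cos u$ and the tent function $\Lambda(u)=\max(0,1-|u|)$. An even real function on $\bZ$ that is finitely supported, or periodic, is positive definite if and only if the corresponding Fourier transform is nonnegative. Consequently,
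\begin{equation}\label{eq:inner}
\sum_z\phi(z)\psi(z)\geq0\quad\text{if $\phi,\psi$ are positive definite on $\bZ$ and $\phi$ is finitely supported.}
\end{equation}

The following theorem combines Spencer's discrepancy bound with the bound on linear discrepancy of Lov\'asz, Spencer and Vesztergombi.

\begin{theorem}[\cite{Spe,LSV}]\label{thm:spencer}
Let $M$ be a matrix with entries in $[-1,1]$, having $m$ rows and at most $s\leq m$ columns. For every vector $v$ with entries in $[0,1]$, there is a vector $v'$ with entries in $\{0,1\}$ such that $\|M(v-v')\|_\infty=O\big(\sqrt{s\log(em/s)}\big)$.
\end{theorem}

\begin{corollary}\label{cor:round}
Let $I\subseteq[d]$ with $|I|\leq s\leq d$, and let $v:I\to[0,1]$. Then there is $v':I\to\{0,1\}$ such that
$$\max_x\Big|\sum_{a\in I}(v(a)-v'(a))\cos(2\pi ax)\Big|=O\big(\sqrt{s\log(ed/s)}\big).$$
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:spencer} with one row for each of $10d$ equally spaced values of $x$. By Bernstein's inequality, the maximum over $\bT$ is at most twice the maximum over these points.
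\end{proof}

\section{The cube-root bound}\label{sec:lower}

Fix a set $A$ of $n$ positive integers, and put
$$\kappa=2K(A)+1,\qquad W(x)=\kappa+2\sum_{a\in A}\cos(2\pi ax).$$
Then $W$ is even, $W\geq1$ and $\int W=\kappa$. Every Fourier coefficient of the nonnegative function $W-1$ is at most its mean, so $2K(A)\geq1$. Hence $\kappa\leq4K(A)$, and it is enough to bound $\kappa$ from below. Also, $\kappa\leq 2n+1$.

\subsection{Main lemma}

\begin{lemma}\label{lem:triple}
Let $H$ be a real odd trigonometric polynomial with frequencies in $A\cup-A$. Let $\tau:\bR\to\bR$ be odd, nondecreasing and $1$-Lipschitz, and put $\phi=\tau(H/W)$. Then
$$\int W^2\phi^2\leq2\kappa^2\int\phi H.$$
\end{lemma}

\begin{proof}
Comparing Fourier coefficients gives $W*W=W+\kappa^2-\kappa$ and $W*H=H$. Let $\nu$ be the measure $W(x_1)W(x_2)W(x_3)\,dx_1dx_2$ on the triples with $x_1+x_2+x_3=0$. It is invariant under permuting the three points, and the marginal density of each point is $W(W+\kappa^2-\kappa)\geq W^2$. Write $s_i=H(x_i)/W(x_i)$ and $\phi_i=\tau(s_i)$. Then
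\begin{align*}
\int\phi_1s_1\,d\nu&=\int\phi H(W+\kappa^2-\kappa),\\
\int\phi_1s_2\,d\nu&=\int\phi(x)W(x)(H*W)(-x)\,dx=-\int\phi HW.
\end{align*}
Adding these and using symmetry, we get
\begin{equation}\label{eq:pair}
\int(\phi_1+\phi_2)(s_1+s_2)\,d\nu=2(\kappa^2-\kappa)\int\phi H\leq2\kappa^2\int\phi H,
\end{equation}
where we used that $\phi H\geq0$. Since $\phi_1+\phi_2=\tau(s_1)-\tau(-s_2)$, the assumptions on $\tau$ show that the integrand on the left of \eqref{eq:pair} is at least $(\phi_1+\phi_2)^2$. Finally,
$$(\phi_1+\phi_2)^2+(\phi_2+\phi_3)^2+(\phi_3+\phi_1)^2=\phi_1^2+\phi_2^2+\phi_3^2+(\phi_1+\phi_2+\phi_3)^2.$$
Integrating this gives $\int(\phi_1+\phi_2)^2\,d\nu\geq\int\phi_1^2\,d\nu\geq\int W^2\phi^2$.
\end{proof}

\subsection{The conjugate function}

The first estimate in the next lemma is the classical bound of Zygmund. For the second we use a subharmonic test function, following the method of Pichorides \cite{Pic}.

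\begin{lemma}\label{lem:conj}
Let $H(x)=2\sum_{a\in A}\sin(2\pi ax)$ and $L=1+\log(4n+1)$. Then
$$\int|H|\leq\frac2\pi\kappa L\qquad\text{and}\qquad\int W|H|\geq\frac{\pi n}{2L}.$$
\end{lemma}

\begin{proof}
The polynomial $F(z)=\kappa+2\sum_{a\in A}z^a$ equals $W+iH$ on the unit circle. So on the closed unit disc we have $\operatorname{Re}F\geq1$ and $\log|F|\leq L-1$. For $\zeta=x+iy$ with $x>0$ and argument $\vartheta\in(-\pi/2,\pi/2)$, we will use that
\begin{equation}\label{eq:arg}
x|\vartheta|\leq|y|\qquad\text{and}\qquad(\pi/2-|\vartheta|)|y|\leq x.
\end{equation}

The harmonic function $\operatorname{Re}(F\log F)$ has the value $\kappa\log\kappa\geq0$ at the origin. By the mean value property, $\int|H||\arg F|\leq\int W\log|F|\leq\kappa(L-1)$. By \eqref{eq:arg}, $\frac\pi2|H|\leq|H||\arg F|+W$, and the first estimate follows.

For the second, consider the harmonic function $v(\zeta)=\operatorname{Im}(\zeta^2\log\zeta)$ on the half-plane $x>2/3$, and let
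$$u(\zeta)=\operatorname{sgn}(y)v(\zeta)=2x|y|\log|\zeta|+|\vartheta|(x^2-y^2).$$
On the real axis, $v=0$ and $\partial_yv=x(2\log x+1)>0$. Thus $u=|v|$ near the real axis, while $u$ is harmonic away from it. So $u$ is subharmonic. By \eqref{eq:arg}, we have $u(\zeta)\leq2x|y|(1+\log|\zeta|)-\frac\pi2y^2$. Therefore
$$0=u(F(0))\leq\int u(W+iH)\leq2L\int W|H|-\frac\pi2\int H^2.$$
As $\int H^2=2n$, this is the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $H$ and $L$ be as in Lemma~\ref{lem:conj}, and apply Lemma~\ref{lem:triple} with $\tau(s)=\max(-1,\min(s,1))$. This gives
$$\int\min(W,|H|)^2\leq2\kappa^2\int|H|\leq\frac4\pi\kappa^3L.$$
We also have $\int\max(W,|H|)^2\leq\int(W^2+H^2)=\kappa^2+4n$. By the Cauchy--Schwarz inequality,
$$\Big(\frac{\pi n}{2L}\Big)^2\leq\Big(\int W|H|\Big)^2\leq\frac4\pi\kappa^3L(\kappa^2+4n).$$
Hence either $\kappa^2\geq n$, or $\kappa^3\geq\pi^3n/(80L^3)$. In both cases $\kappa=\Omega(n^{1/3}/\log n)$.

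For the second statement, let $d=\max A\leq Cn$. By the Fej\'er--Riesz theorem, $W=|P|^2$ for a trigonometric polynomial $P$ of degree at most $d$. Then $(W')^2/W\leq4|P'|^2$, and $\int|P'|^2\leq(2\pi d)^2\kappa$. Lemma~\ref{lem:triple} with $H=W'$ and $\tau(s)=s$ gives
$$2(2\pi)^2\sum_{a\in A}a^2=\int(W')^2\leq2\kappa^2\int\frac{(W')^2}{W}\leq8(2\pi d)^2\kappa^3.$$
Since $\sum_{a\in A}a^2\geq n^3/3$, we conclude that $\kappa^3\geq n/(12C^2)$.
\end{proof}

\section{The counterexample}\label{sec:upper}

Here we prove Theorem~\ref{thm:upper}, taking Theorem~\ref{thm:cyclic} for granted. Throughout the section, $\delta>0$ is sufficiently small.

\subsection{Choosing the cutoffs}

A random variable with values in $[0,1]$ and mean $\rho$ has variance at most $\rho(1-\rho)$, with equality exactly when it is Boolean. So conditions (b) and (c) below say that $\rho+\sum_mZ_m\phi_m$ is nearly Boolean.

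\begin{lemma}\label{lem:cutoff}
There are positive definite functions $\rho,\phi_1,\dots,\phi_R$ on $\bR$, and a random vector $Z\in\bR^R$ with mean zero and identity covariance matrix, with the following properties.
\begin{itemize}
\item[(a)] We have $0\leq\rho\leq1/2$, the function $\rho$ is supported on $[-4,4]$, and each $\phi_m$ is supported on $[-1,1]$. Moreover, $R$, $|Z|$, and the suprema and Lipschitz constants of all these functions are at most $\delta^{-O(1)}$.
\item[(b)] We always have $\delta^2/2\leq\rho(u)+\sum_mZ_m\phi_m(u)\leq1-\delta^2/2$ for all $|u|\leq1$.
\item[(c)] $\int\rho\geq1/150$ and $\int\big(\rho-\rho^2-\sum_m\phi_m^2\big)\leq O(\delta)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $w=\Lambda/10$ and $\rho_0=\frac12(1-\sqrt{1-4w^2})$, so that $\rho_0(1-\rho_0)=w^2$. The function $\rho_0$ is a power series in $w$ with nonnegative coefficients, so it is positive definite. Hence so is
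$$\rho(u)=\rho_0(u)+2\delta\Lambda(u/4)+\tfrac13\Lambda(u/\delta).$$
We have $\rho\leq0.4$ and $\int\rho\geq\int w^2=1/150$, and $\rho$ is $O(1/\delta)$-Lipschitz. Put $\bar w=\sqrt{\rho(1-\rho)}$. Then $\bar w^2-w^2=(\rho-\rho_0)(1-\rho-\rho_0)$, which gives
\begin{equation}\label{eq:defect}
\int(\rho-\rho^2-w^2)=O(\delta).
\end{equation}
On $[-2,2]$ we have $\rho\geq\rho_0+\delta$, so $\bar w^2-w^2\geq\delta/2$, and thus $w\leq(1-\delta)\bar w$. On $[-\delta/4,\delta/4]$ we have $\rho\geq1/4$, and thus even $2w\leq(1-\delta)\bar w$.

For $t\in[0,2)$, let $\zeta_t$ be the random variable with mean $0$ and variance $1$ for which $\rho(t)+\bar w(t)\zeta_t\in\{0,1\}$. Then $|\zeta_t|\leq\delta^{-1/2}$, and the previous two inequalities give
\begin{equation}\label{eq:room}
\rho(t)+w(t)\zeta_t\in[\delta^2,1-\delta^2],\qquad\text{and}\qquad\rho(t)+2w(t)\zeta_t\in[\delta^2,1-\delta^2]\ \text{ if }t\leq\delta/4.
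\end{equation}

Next, we build a random even function on the circle $\bR/4\bZ$. Let $\ell=1/\lceil\delta^{-4}\rceil$, choose $s\in[0,\ell)$ uniformly at random, and let $t$ range over $(s+\ell\bZ)\cap[0,2)$. Given $s$, take the $\zeta_t$ to be independent. With $\chi$ the indicator function of $[-\ell/2,\ell/2]$, define
$$X_0(v)=\sum_t\zeta_t\big(\chi(v-t)+\chi(v+t)\big).$$
We ignore the finitely many jumps of $X_0$. At most two of the indicators are nonzero at any point, so $|X_0|\leq2\delta^{-1/2}$. If $\ell<|v|<3/2$, then $X_0(v)=\zeta_t$ for some $t$ within $\ell$ of $|v|$. If $|v|\leq\ell$, then $X_0(v)$ is a convex combination of $0$ and numbers $2\zeta_t$ with $t\leq2\ell$. In both cases, \eqref{eq:room} shows that $\rho(v)+w(v)X_0(v)$ is within $O(\ell/\delta)$ of $[\delta^2,1-\delta^2]$.

Let $X$ be the convolution of $X_0$ with the Fej\'er kernel of degree $R-1$, where $R=\ell^{-3}$. This kernel has mass $O(\ell)$ outside $[-\ell^2,\ell^2]$. So $X(u)$ is within $O(\ell\delta^{-1/2})$ of an average of values $X_0(v)$ with $|v-u|\leq\ell^2$. As $\ell/\delta\leq\delta^3$, it follows that
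\begin{equation}\label{eq:range}
\delta^2/2\leq\rho(u)+w(u)X(u)\leq1-\delta^2/2\qquad\text{for }|u|\leq1.
\end{equation}
If $2\ell\leq|u|\leq1$, then with probability $1-O(\ell)$ over $s$, no jump of $X_0$ is within $\ell^2$ of $u$. In that case $X(u)=\zeta_t+O(\ell\delta^{-1/2})$ for a single $t$. Hence $\bE X(u)^2\geq1-O(\delta)$ for such $u$, and
\begin{equation}\label{eq:var}
\int w^2\,\bE X^2\geq\int w^2-O(\delta).
\end{equation}

Finally, write the Fej\'er mean of $\chi$ as $\sum_{m=0}^{R-1}b_m\cos(\pi mu/2)$, where $|b_m|\leq1$. Then
$$X(u)=\sum_{m=0}^{R-1}2b_mU_m\cos(\pi mu/2),\qquad\text{where}\qquad U_m=\sum_t\zeta_t\cos(\pi mt/2).$$
The $U_m$ have mean zero, and averaging over $s$ gives
$$\bE U_mU_{m'}=\frac1\ell\int_0^2\cos(\pi mt/2)\cos(\pi m't/2)\,dt.$$
This is $0$ if $m\neq m'$, and it is $1/\ell$ or $2/\ell$ if $m=m'$. Let $Z_{m+1}=\pm U_m/\|U_m\|_2$, with the sign of $b_m$, and let
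$$\phi_{m+1}(u)=2|b_m|\,\|U_m\|_2\,w(u)\cos(\pi mu/2).$$
These functions are positive definite, and (a) holds. We have $wX=\sum_mZ_m\phi_m$, and so $w^2\,\bE X^2=\sum_m\phi_m^2$. Thus (b) is \eqref{eq:range}, and (c) follows from \eqref{eq:defect} and \eqref{eq:var}.
\end{proof}

\subsection{A nearly Boolean function}

\begin{lemma}\label{lem:fractional}
There is an absolute constant $C_1$ such that for every $n\geq\exp\exp(\delta^{-C_1})$, there is an even function $f:\bZ\to[0,1]$, supported on an interval of length $O(n)$, with
$$\widehat f\geq-O(\delta\sqrt n),\qquad\sum_zf(z)=(2+O(\delta))n,\qquad\sum_zf(z)(1-f(z))=O(\delta n).$$
\end{lemma}

\begin{proof}
Take $\rho$, $\phi_m$ and $Z$ from Lemma~\ref{lem:cutoff}, and put $P=\sum_m\phi_m(0)$. Choose $B=\delta^{-O(1)}$ that is at least $R$, $|Z|$ and $(P+1)/\delta^3$. Let $\cC$ be the closed convex set of vectors $v\in\bR^R$ with
$$\delta^2/2\leq\rho(u)+\sum_mv_m\phi_m(u)\leq1-\delta^2/2\qquad\text{for all }|u|\leq1.$$
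Put $x=(2n/\int\rho)^{1/2}$. By the prime number theorem with its classical error term, there are primes $p<q$ in $[x,(1+1/\log x)x]$. Their product satisfies $N\int\rho=(2+O(\delta))n$, and in particular $N=\Theta(n)$. If $C_1$ is large enough, Theorem~\ref{thm:cyclic} applies. We regard the resulting $g_m$ as periodic functions on $\bZ$, write $\tilde\rho(z)=\rho(z/N)$ and $\tilde\phi_m(z)=\phi_m(z/N)$, and define
$$f=\tilde\rho+\sum_m\tilde\phi_mg_m.$$
This function is even and supported on $[-4N,4N]$. By (i) of Theorem~\ref{thm:cyclic}, its values for $|z|\leq N$ are within $O(P/B)=O(\delta^3)$ of $[\delta^2/2,1-\delta^2/2]$. For other $z$ it equals $\tilde\rho$. So $0\leq f\leq1$.

By (iii), there is $0\leq\eta=O(\sqrt N/B)$ such that each $g_m^*=g_m+\eta\mathbf 1_{N\bZ}$ is positive definite. Since $\tilde\phi_m$ vanishes on $N\bZ\setminus\{0\}$, we have
$$f^*:=\tilde\rho+\sum_m\tilde\phi_mg_m^*=f+\eta P\,\mathbf 1_{\{0\}}.$$
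The function $f^*$ is positive definite, so $\widehat f\geq-\eta P\geq-O(\delta\sqrt n)$.

Next, we estimate $\sum_zf(z)$. The Fourier transform of $\tilde\phi_m$ is nonnegative, and its average over the points $\xi/N$ is $\phi_m(0)$. So Fourier inversion and (iii) give $|\sum_z\tilde\phi_m(z)g_m(z)|=O(B\sqrt N)\phi_m(0)$. By (a) of Lemma~\ref{lem:cutoff}, replacing the Riemann sums in this proof by integrals costs only $\delta^{-O(1)}$. Therefore
\begin{equation}\label{eq:sum}
\sum_zf(z)=N\int\rho+O(\delta N)=(2+O(\delta))n.
\end{equation}

It remains to bound $\sum_zf(z)^2$ from below. When we expand $\sum_zf^*(z)^2$, all cross terms are nonnegative by \eqref{eq:inner}. Let $\mu_m$ be the mean of $(g_m^*)^2$ over a period. By (ii) and $g(0)=0$, we have $\mu_m\geq1-O(\delta)$. The periodic function $(g_m^*)^2$ is positive definite, and so it remains positive definite after subtracting its mean. Applying \eqref{eq:inner} to $\tilde\phi_m^2$ and $(g_m^*)^2-\mu_m$, we get
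$$\sum_zf^*(z)^2\geq\sum_z\tilde\rho(z)^2+\sum_m\mu_m\sum_z\tilde\phi_m(z)^2\geq N\int\Big(\rho^2+\sum_m\phi_m^2\Big)-O(\delta N).$$
Here we used that $\sum_m\phi_m^2\leq1$, which follows from (b). Replacing $f^*$ by $f$ changes the left-hand side by $O(\delta N)$. Subtracting from \eqref{eq:sum} and using (c) proves the last assertion.
\end{proof}

\subsection{Rounding}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $n$ be large, put $\delta=(\log\log n)^{-1/(2C_1)}$, and let $n'=\lfloor(1-C_2\delta)n\rfloor$ for a large constant $C_2$. Take $f$ from Lemma~\ref{lem:fractional} with $n'$ in place of $n$, and restrict it to the positive integers. It is then supported on $[d]$ for some $d=\Theta(n)$, and it satisfies
$$\sum_{a\in[d]}f(a)\cos(2\pi ax)\geq-O(\delta\sqrt n),\qquad\sum_{a\in[d]}f(a)=(1+O(\delta))n'.$$

Put $\tau=\delta^{1/3}$, and let $I_0$ and $I_1$ be the sets of $a\in[d]$ with $f(a)\leq\tau$ and $f(a)\geq1-\tau$, respectively. Apply Corollary~\ref{cor:round} to $f/\tau$ on $I_0$ and to $(1-f)/\tau$ on $I_1$. This replaces $f$ by a function $f_1$ with values in $\{0,\tau\}$ on $I_0$ and in $\{1-\tau,1\}$ on $I_1$, and changes the cosine sum by $O(\tau\sqrt n)$.

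The case $x=0$ of the corollary shows that the number of $a\in I_0$ with $f_1(a)=\tau$ is at most $\sum_{a\in I_0}f(a)/\tau+O(\sqrt n)$. This is $O(\delta n/\tau)$, because $f\leq2f(1-f)$ on $I_0$. The same bound holds for the number of $a\in I_1$ with $f_1(a)=1-\tau$. It also holds for the number of $a\notin I_0\cup I_1$, since there $f(1-f)\geq\tau/2$. Hence $f_1$ has only $O(\delta^{2/3}n)$ values outside $\{0,1\}$.

A second application of Corollary~\ref{cor:round} rounds these values, and changes the cosine sum by $O\big(\delta^{1/3}\sqrt{n\log(1/\delta)}\big)$. We obtain a set $A_0$ with $K(A_0)=O(\delta^{1/4}\sqrt n)$ and $|A_0|=(1+O(\delta))n'$. If $C_2$ is large enough, then $m=n-|A_0|$ satisfies $0\leq m=O(\delta n)$.

To reach the exact size $n$, let $k\geq1$ be maximal with $\binom k2\leq m$. The $\binom k2$ numbers $2^j-2^i$ with $0\leq i<j<k$ have cosine sum $\frac12(|\sum_je(2^jx)|^2-k)\geq-k/2$. Adding at most $k$ further integers gives an $m$-element set whose cosine sum is at least $-O(\sqrt{\delta n})$. Dilate it so that it is disjoint from $A_0$, and let $A$ be the union. Then $|A|=n$ and $K(A)=O(\delta^{1/4}\sqrt n)$. This proves the theorem for any $c<1/(8C_1)$.
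\end{proof}

\section{Construction --- Phase 1}\label{sec:phase1}

In this section and the next, $B$, $R$, $Z$ and $\cC$ are as in Theorem~\ref{thm:cyclic}. Let $Y\in\bR^R$ have independent coordinates, each equal to $B$ with probability $1/(B^2+1)$ and to $-1/B$ otherwise. Like $Z$, it has mean zero and identity covariance matrix. Its values lie in $\cC'=[-1/B,B]^R$, and $|Y|\leq B^2$. Note that both $\cC$ and $\cC'$ contain $0$.

We first construct the two families on the discrete cube.

\begin{lemma}\label{lem:cube}
There are $r=O(\log B)$, $T\leq\exp(B^{O(1)})$, and functions $\Phi_\alpha,\Psi_\alpha:\{-1,1\}^r\to\bR^R$ of mean zero, for $\alpha\in[T]$, such that the following hold.
\begin{itemize}
\item[(a)] All values of $\Phi_\alpha$ are within $O(1/B)$ of $\cC$, and all values of $\Psi_\alpha$ are within $O(1/B)$ of $\cC'$.
\item[(b)] For each $m$, the $m$-th coordinates satisfy $\frac1T\sum_\alpha\|\Phi_{\alpha,m}\|_2^2\geq1-O(1/B)$, where the norm is taken with respect to the uniform probability measure.
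\item[(c)] All Fourier coefficients have norm at most $1$, and for every nonempty $S\subseteq[r]$ there is a permutation $\sigma_S$ of $[T]$ with $\widehat{\Phi_\alpha}(S)=\widehat{\Psi_{\sigma_S(\alpha)}}(S)$ for all $\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $M=2^r$ with $B^{1000}\leq M<2B^{1000}$, and put $\tau=M^{-0.01}$. Define random functions
$$\Phi^0(u)=Z_u+\tau G_u,\qquad\Psi^0(u)=Y_u+\tau G_u'.$$
Here $Z_u$ and $Y_u$ are copies of $Z$ and $Y$, the vectors $G_u$ and $G_u'$ are standard Gaussians, and all of them are independent.

\begin{claim}\label{cl:tv}
For nonempty $S$, the laws of $\widehat{\Phi^0}(S)$ and $\widehat{\Psi^0}(S)$ are at total variation distance at most $M^{-0.9}$.
\end{claim}

\begin{proof}
We use Lindeberg's replacement method. The vector $\sqrt M\,\widehat{\Phi^0}(S)$ is distributed as
$$M^{-1/2}(X_1+\dots+X_{M/2})+\tau G,$$
where $G$ is a standard Gaussian and each $X_i$ is a difference of two independent copies of $Z$. The same holds for $\Psi^0$, with differences $X_i'$ of copies of $Y$. Both $X_i$ and $X_i'$ are symmetric and have covariance $2I$, so their moments agree up to order three. Their norms are at most $2B^2$.

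For a Borel set $E$, the function $h(x)=\mathbb P(x+\tau G\in E)$ has fourth derivative $O(\tau^{-4})$ in every unit direction. By Taylor's theorem, replacing one $X_i$ by $X_i'$ changes the expectation of $h(M^{-1/2}\sum_iX_i)$ by $O(B^8M^{-2}\tau^{-4})$. The total change is $O(B^8M^{-0.96})\leq M^{-0.9}$.
\end{proof}

Call $\Phi^0$ \emph{typical} if $|\tau G_u|\leq1/B$ for all $u$, and $|\widehat{\Phi^0}(S)|\leq M^{-0.4}$ for all $S$, including $S=\emptyset$. Each coordinate of $\sqrt M\,\widehat{\Phi^0}(S)$ is subgaussian with variance parameter $O(B^2)$, by Hoeffding's lemma. So a union bound shows that $\Phi^0$ is typical with probability at least $1-1/M$.

If $\Phi^0$ is not typical, put $\Phi^1=0$. Otherwise, obtain $\Phi^1$ by deleting the constant term of $\Phi^0$, and rounding every coordinate of every other Fourier coefficient towards zero to a multiple of $M^{-2}$. This changes each value by at most $M^{-0.4}+\sqrt R/M\leq1/B$. Thus $|\Phi^1(u)-Z_u|\leq2/B$ in the typical case. It follows that $\Phi^1$ is always within $2/B$ of $\cC$, and that $\bE\|\Phi^1_m\|_2^2\geq1-O(1/B)$. Define $\Psi^1$ from $\Psi^0$ in the same way. It is always within $2/B$ of $\cC'$.

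The coefficients of $\Phi^1$ and $\Psi^1$ have norm at most $M^{-0.4}$, and they lie in a fixed set of at most $V=(3M^2)^R$ vectors. By Claim~\ref{cl:tv}, the laws of $\widehat{\Phi^1}(S)$ and $\widehat{\Psi^1}(S)$ are at distance at most $3M^{-0.9}$.

Take $T_0=(MV)^{10}$ independent samples of each of $\Phi^1$ and $\Psi^1$. By Chebyshev's inequality and a union bound, we can fix an outcome with two properties. First, in both samples, each value of each coefficient occurs with frequency within $1/(MV)$ of its probability. Second, the sample average of $\|\Phi^1_m\|_2^2$ is at least $1-O(1/B)$ for each $m$. For each nonempty $S$, we can then pair off equal coefficients at $S$ between the two samples, leaving $n_S\leq4M^{-0.9}T_0$ unpaired coefficients on each side.

To absorb the unpaired coefficients, add $T_1=\lceil T_0/B\rceil$ new functions to each family, initially zero. List the unpaired coefficients of the second sample, grouped by $S$, and deal them out cyclically to the new functions of the first family. Each dealt vector becomes the coefficient of its recipient at the same set $S$. Since $n_S\leq T_1$, no function receives two coefficients at the same $S$. Each function receives at most $4BM^{0.1}+1$ coefficients in total, so its values have norm at most $(4BM^{0.1}+1)M^{-0.4}\leq1/B$. Do the same with the roles of the two families exchanged.

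Now, for each $S$, the two families have the same multiset of coefficients at $S$. It consists of the paired coefficients, the unpaired ones from both sides, and $T_1-n_S$ zeros. This gives (c) with $T=T_0+T_1$. The new functions satisfy (a) because $0\in\cC\cap\cC'$, and they change the average in (b) by a factor of at least $1-O(1/B)$.
\end{proof}

Next, we move these functions to the torus $\bT^r$. Let $J=\lceil rB\rceil^2$, and let $\cF$ be the set of nonzero vectors in $\{-J,\dots,J\}^r$.

\begin{corollary}\label{cor:torus}
There are vectors $c_\alpha(k)\in\bR^R$ of norm at most $1$, and permutations $\sigma_k$ of $[T]$ depending only on the support of $k\in\cF$, such that
$$\Phi_\alpha(\theta)=\sum_{k\in\cF}c_\alpha(k)e(k\cdot\theta)\qquad\text{and}\qquad\Psi_\beta(\theta)=\sum_{k\in\cF}c_{\sigma_k^{-1}(\beta)}(k)e(k\cdot\theta)$$
are $\bR^R$-valued functions on $\bT^r$ satisfying (a) and (b) of Lemma~\ref{lem:cube}.
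\end{corollary}

\begin{proof}
Let $\psi$ be the Fej\'er mean of degree $J$ of $\operatorname{sgn}\cos(2\pi\theta)$. It is even, it has mean zero, and $|\psi|\leq1$. Also $\|\psi\|_2^2=1-O(\log J/J)$, so $\|\psi\|_2^{2r}\geq1-O(1/B)$. Replace each function $\Phi$ in the two families of Lemma~\ref{lem:cube} by
$$\theta\mapsto\sum_S\widehat\Phi(S)\prod_{i\in S}\psi(\theta_i).$$
The new values are convex combinations of the old ones, so (a) is preserved. The products are orthogonal and have squared norm at least $\|\psi\|_2^{2r}$, so (b) is preserved. If $k$ has support $S$, then the coefficient of $e(k\cdot\theta)$ is $\widehat\Phi(S)$ times the product of the Fourier coefficients of $\psi$ at $k_i$, $i\in S$. So we may take $\sigma_k=\sigma_S$.
\end{proof}

\section{Construction --- Phase 2}\label{sec:phase2}

We now assemble the polynomials of Corollary~\ref{cor:torus} into a single function on $\bF_p\times\bF_q$. We need a finite form of the Rokhlin lemma for $\bZ^d$; see \cite{OW} for the general theory.

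\begin{lemma}\label{lem:tile}
Let $0<\eps<1$, let $G$ be a finite abelian group, and let $Q\subseteq\bZ^d$ be a box with at most $L$ points along each side. Let $\varphi:\bZ^d\to G$ be a homomorphism whose kernel has no nonzero vector of length less than $4Ld^{3/2}/\eps$. Then $\varphi$ is injective on $Q$, and some pairwise disjoint translates of $\varphi(Q)$ cover at least $(1-\eps)|G|$ elements.
\end{lemma}

\begin{proof}
Injectivity is clear. By treating each coset of the image separately, we may assume that $\varphi$ is surjective. Let $V$ be the Voronoi cell of the lattice $\ker\varphi$. It is convex, it has volume $|G|$, and no two points of its interior are congruent modulo the lattice. It contains the ball of radius $2Ld^{3/2}/\eps$ about the origin.

Tile $\bR^d$ with half-open boxes whose integer points are translates of $Q$. These have diameter at most $L\sqrt d$. By convexity, every box that meets $(1-\eps/d)V$ lies in the interior of $V$. So $\varphi$ is injective on the integer points of all these boxes together, and the number of these points is at least $(1-\eps/d)^d|G|\geq(1-\eps)|G|$.
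\end{proof}

\subsection{Labelling the rows and columns}

Let $\cP$ contain exactly one of $\pm k$ for each $k\in\cF$ whose coordinates have greatest common divisor $1$. Each $k\in\cF$ can be written uniquely as $jk_0$ with $k_0\in\cP$ and $1\leq|j|\leq J$.

Let $\Gamma\cong\{\pm1\}\times\bZ^D$ be the multiplicative abelian group generated by $-1$ and by the following $D$ free generators: the primes up to $J$, and a formal symbol $[k,\alpha]$ for each $k\in\cP$ and $\alpha\in[T]$. For $k=jk_0$ as above, put $[k,\alpha]=j\cdot[k_0,\alpha]\in\Gamma$. The elements $[k,\alpha]$ with $k\in\cF$ and $\alpha\in[T]$ are distinct, and all their exponents are at most $J$.

Put $h=\lceil JB|\cF|\rceil$ and $L=\lceil4BDh\rceil\geq T$, and let
$$Q=\{\pm1\}\times\{0,\dots,L-1\}^D\subseteq\Gamma.$$
All of $|\cF|$, $D$, $h$ and $L$ are at most $\exp(B^{O(1)})$. To deal with the boundary of $Q$, we use a weight that decays slowly towards it. Let $\Delta(\gamma)$ be the $\ell_\infty$-distance from the exponent vector of $\gamma$ to $\bZ^D\setminus\{0,\dots,L-1\}^D$, and define
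$$\omega(\gamma)=\min\big(1,\max(0,\Delta(\gamma)-J)/h\big).$$
This weight does not depend on the sign of $\gamma$. For all $k\in\cF$ and $\alpha\in[T]$, it has the following properties.
\begin{itemize}
\item[(W1)] If $\omega(\gamma)>0$, then $\gamma$ and $\gamma[k,\alpha]$ are in $Q$.
\item[(W2)] $|\omega(\gamma[k,\alpha])-\omega(\gamma)|\leq J/h\leq1/(B|\cF|)$ for every $\gamma\in\Gamma$.
\item[(W3)] The proportion of $\gamma\in Q$ with $\omega(\gamma)<1$ is at most $2D(J+h)/L\leq1/B$.
\end{itemize}

The next lemma maps $\Gamma$ into both fields. The symbol $[k,\alpha]$ becomes a linear form in $k$ in each of them. In $\bF_p$ this form is attached to $\alpha$, while in $\bF_q$ it is attached to $\sigma_k(\alpha)$.

\begin{lemma}\label{lem:labels}
Let $p<q$ be primes with $p\geq\exp\exp(B^C)$, where $C$ is a large absolute constant. Then there are homomorphisms $\lambda:\Gamma\to\bF_p^*$ and $\mu:\Gamma\to\bF_q^*$ sending $-1$ to $-1$, vectors $a_1,\dots,a_T\in\bF_p^r$ and $b_1,\dots,b_T\in\bF_q^r$, and elements $t,\xi_1,\dots,\xi_I\in\bF_p^*$ and $s,y_1,\dots,y_I\in\bF_q^*$, such that the following hold.
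\begin{itemize}
\item[(a)] For all $k\in\cF$ and $\alpha\in[T]$, writing $\beta=\sigma_k(\alpha)$, we have
$$t^\beta\lambda([k,\alpha])=k\cdot a_\alpha\qquad\text{and}\qquad s^\alpha\mu([k,\alpha])=k\cdot b_\beta.$$
\item[(b)] The elements $\xi_it^\beta\lambda(\gamma)$ with $(i,\beta,\gamma)\in[I]\times[T]\times Q$ are distinct. So are the elements $y_is^\alpha\mu(\gamma)^{-1}$ with $(i,\alpha,\gamma)\in[I]\times[T]\times Q$.
\item[(c)] $IT|Q|\geq(1-1/B)(p-1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $h_1=\lceil4BL(D+1)^{3/2}\rceil$ and $h_2=(TD+1)h_1$. Choose $t$ and all entries of the $a_\alpha$ independently and uniformly from $\bF_p$. Since $p>2J^2$, distinct vectors of $\cP$ are not proportional modulo $p$. So $t$ and the $k\cdot a_\alpha$, for $k\in\cP$ and $\alpha\in[T]$, are pairwise non-proportional nonzero linear forms in the random variables. The probability that one of them vanishes is at most $(D+1)/p$.

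Consider a relation
\begin{equation}\label{eq:relation}
t^{n_0}\prod_{\ell\leq J\text{ prime}}\ell^{\,n_\ell}\prod_{k\in\cP,\,\alpha\in[T]}(k\cdot a_\alpha)^{n_{k,\alpha}}=\pm1,
\end{equation}
whose exponents are integers of absolute value at most $h_2$, not all zero. If it involves only the primes $\ell$, then it is false, because $p>2J^{Jh_2}$. Otherwise, clear the denominators. By unique factorization of polynomials, we get a nontrivial polynomial equation of degree at most $(D+1)h_2$. By the Schwartz--Zippel lemma, it holds with probability at most $(D+1)h_2/p$. There are at most $2(2h_2+1)^{D+1}\leq\exp\exp(B^{O(1)})$ relations. So if $C$ is large, we can fix a choice in which no form vanishes and no relation \eqref{eq:relation} holds.

Let $\lambda$ send $-1$ and the primes up to $J$ to their residues, and define $\lambda([k,\alpha])$ for $k\in\cP$ by the first equation in (a). This equation then holds for all $k\in\cF$, since $\sigma_{jk}=\sigma_k$.

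The element $t$ and the images of the $D$ free generators define a homomorphism $\bZ^{D+1}\to\bF_p^*/\{\pm1\}$. A nonzero vector of length less than $h_1$ in its kernel would give a relation \eqref{eq:relation}. So Lemma~\ref{lem:tile} applies with $\eps=1/B$ and the box $[T]\times\{0,\dots,L-1\}^D$. Lifting the translates to $\bF_p^*$ gives the elements $\xi_i$.

The argument in $\bF_q$ is the same, with the box $[T]\times\{-L+1,\dots,0\}^D$. Here the forms $k\cdot b_{\sigma_k(\alpha)}$ are pairwise non-proportional because each $\sigma_k$ is a permutation. Finally, let $I$ be the smaller of the two numbers of translates.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:cyclic}]
Identify $\bZ/N\bZ$ with $\bF_p\times\bF_q$, so that the Fourier coefficients of $g$ are the sums
$$\widehat g(\xi,\eta)=\sum_{x,y}g(x,y)e(-x\xi/p-y\eta/q).$$
Take the data of Corollary~\ref{cor:torus} and Lemma~\ref{lem:labels}. If $y=y_is^\alpha\mu(\gamma)^{-1}$ with $(i,\alpha,\gamma)\in[I]\times[T]\times Q$, define
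$$g(x,y)=\omega(\gamma)\,\Phi_\alpha\big(x\xi_i\lambda(\gamma)a_\alpha/p\big).$$
For all other $y$, including $y=0$, put $g(x,y)=0$. Negating $y$ corresponds to negating $\gamma$, so $g$ is even. Property (i) holds because $0\leq\omega\leq1$ and $0\in\cC$.

By (a) of Lemma~\ref{lem:labels}, the row indexed by $(i,\alpha,\gamma)$ has the expansion
\begin{equation}\label{eq:row}
g(x,y)=\omega(\gamma)\sum_{k\in\cF}c_\alpha(k)\,e\big(x\,\xi_it^{\sigma_k(\alpha)}\lambda(\gamma[k,\alpha])/p\big).
\end{equation}
If $\omega(\gamma)>0$, then the frequencies in \eqref{eq:row} are distinct, by (W1) and (b) of Lemma~\ref{lem:labels}. So Parseval's identity and (W3) give
$$\sum_{x,y}g_m(x,y)^2=pI\sum_{\gamma\in Q}\omega(\gamma)^2\sum_{\alpha\in[T]}\|\Phi_{\alpha,m}\|_2^2\geq(1-O(1/B))\,pIT|Q|\geq(1-O(1/B))N.$$
The last step uses (c) of Lemma~\ref{lem:labels} and $q\leq(1+1/B)p$. This proves (ii).

Finally, we compute the Fourier transform. By \eqref{eq:row} and (W1), we have $\widehat g(\xi,\eta)=0$ unless $\xi=\xi_it^\beta\lambda(\gamma')$ for some $(i,\beta,\gamma')\in[I]\times[T]\times Q$, and this triple is unique. Fix such a $\xi$. For each $k\in\cF$, the only row whose $k$-th term can contribute at frequency $\xi$ is the one indexed by $(i,\alpha_k,\gamma_k)$, where
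$$\alpha_k=\sigma_k^{-1}(\beta),\qquad\gamma_k=\gamma'[k,\alpha_k]^{-1}.$$
If $\gamma_k\notin Q$, then there is no such row, and $\omega(\gamma_k)=0$. Otherwise, by (a) of Lemma~\ref{lem:labels}, this row is at
$$y=y_is^{\alpha_k}\mu([k,\alpha_k])\mu(\gamma')^{-1}=y_i\mu(\gamma')^{-1}(k\cdot b_\beta),$$
which is linear in $k$. Hence, with $\theta=-\eta y_i\mu(\gamma')^{-1}b_\beta/q\in\bT^r$, we have
$$\widehat g(\xi,\eta)=p\sum_{k\in\cF}\omega(\gamma_k)\,c_{\sigma_k^{-1}(\beta)}(k)\,e(k\cdot\theta).$$
By (W2), this is within $p/B$ of $p\,\omega(\gamma')\Psi_\beta(\theta)$. It is real, because $g$ is real and even. Every coordinate of $\Psi_\beta(\theta)$ lies between $-O(1/B)$ and $O(B)$, and $p\leq\sqrt N$. This proves (iii).
\end{proof}

\section{Further directions}

Our results leave the exponent in Chowla's problem between $1/3$ and $1/2$. The saving in Theorem~\ref{thm:upper} is small for two reasons. Phase~1 uses a number of polynomials that is exponential in $B$, and the box $Q$ in Phase~2 is exponential in that number. A polynomial saving would seem to need a much more economical way to label the rows and columns.

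\begin{question}
Is there an $\eps>0$ such that $K(n)\leq n^{1/2-\eps}$ for all large $n$?
\end{question}

In the other direction, the measure in Lemma~\ref{lem:triple} has total mass $\kappa^3+2n$, so the constant term of $W$ dominates it once $n$ is much smaller than $\kappa^3$. We therefore expect that passing the exponent $1/3$ needs a new idea. It would already be interesting to know whether the logarithm in Theorem~\ref{thm:lower} can be removed for all sets.

\end{document}
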